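\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\title{Symmetry breaking in long-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove spin glass order at low temperature for the $d$-dimensional Edwards--Anderson model with centred Gaussian couplings of variance $|x-y|^{-a}$, for all $d<a<2d$. The spins may belong to any compact matrix group, for example $\{\pm1\}$, $U(1)$ or $SU(n)$. For Ising spins with sufficiently spread-out couplings we also prove replica symmetry breaking, which persists in a weak random field. We start from the gauge transformation used by Garban and Spencer on the Nishimori line. For unbiased disorder it produces a uniformly log-concave measure. This leads to a local and quantitative form of Panchenko's ultrametricity theorem, which can be iterated across scales.
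\end{abstract}

\section{Introduction}

\subsection{Context.}
Garban and Spencer \cite{GS}, building on \cite{AMMSS}, established long-range order for disordered spin systems with values in a compact group. Their disorder is biased, and the bias is tied to the temperature by Nishimori's relation \cite{Nis}. They also recall an identity which indicates that this line avoids the spin glass phase. The present article is about that phase. We remove the bias altogether and ask whether the symmetry is still broken.

For the nearest-neighbour model of Edwards and Anderson \cite{EA}, this is a well-known open problem. Kotliar, Anderson and Stein \cite{KAS} studied a chain whose couplings have variance $|x-y|^{-a}$, and predicted a spin glass phase for $1<a<2$. This chain has become a standard testing ground for finite-dimensional spin glass theory. The rigorous results cover the existence of the free energy \cite{KS}, the high temperature phase \cite{FZ}, and the absence of a transition for $a>2$ \cite{COE}. For vector spins in the plane, symmetry breaking is excluded when $a>4$ \cite{EF}.

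Much less is known about order. It has been established in mean field, on trees, on expanders and on Migdal--Kadanoff lattices. For hierarchical and long-range chains it has been established on the Nishimori line. See \cite{Pei} and the references there. Franz and Toninelli \cite{FT} showed that Kac models behave like mean-field models on the scale of the interaction, which leaves larger scales undecided. To our knowledge, neither the phase predicted in \cite{KAS} nor replica symmetry breaking in such a model had been proved.

Let us describe the method. After Nishimori's gauge transformation, the law of the disorder contains a ratio of two partition functions. On the Nishimori line they cancel, and the bonds become independent \cite[Lemma 2.1]{GS}. Without bias, only the denominator is left. Since a partition function is log-convex, the transformed disorder is \emph{uniformly log-concave}. Hence the energy of any group of couplings is concentrated, however large the surrounding system. This gives Ghirlanda--Guerra identities \cite{GG} for a block of spins, with an error that does not depend on the volume.

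We deduce that two blocks joined by couplings of large total variance $s$ have almost the same overlap. Here we rely on ideas of Panchenko: the invariance of the Gibbs measure under tilting, the duplication of replicas and the barycentre argument of \cite{Pan13}, and the synchronization mechanism of \cite{Pan15,Pan18}. Quantitative ultrametricity was first obtained by Jagannath \cite{Jag}. We need a faster rate, and a new duplication argument gives an error $(\log s)^{-\gamma}$. Two blocks of side $\ell$ at distance about $\ell$ have $s\approx\beta^2\ell^{2d-a}$. So for $a<2d$ the errors can be summed over scales, in the spirit of Dyson's argument for the ferromagnetic chain \cite{Dys}. The cost of a mismatch between overlaps was studied heuristically in \cite{FPV}.

The results are stated in the rest of this section. Section \ref{s.gauge} contains the gauge transformation. Section \ref{s.order} proves long-range order, assuming one lemma on the synchronization of overlaps, which is proved in Section \ref{s.sync}. Section \ref{s.rsb} treats replica symmetry breaking, and Section \ref{s.final} discusses sharpness and open questions.

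\subsection{The long-range spin glass.}
Let $G$ be a closed subgroup of $O(m)$. Unitary groups are included by viewing $\mathbb C^n$ as $\R^{2n}$. For $m\times m$ matrices we set
\[
M\cdot M'=\tfrac1m\Tr (M^TM'),\qquad |M|^2=M\cdot M,
\]
so that elements of $G$ have norm one. Let $\T=(\Z/L\Z)^d$. We write $|x-y|$ for the $\ell^\infty$ distance on $\T$ or on $\Z^d$.

\begin{definition}\label{d.model}
Let $v(y)\ge0$ be a function of $|y|$ with $v(0)=0$, and let $\beta>0$ and $h\ge0$. Attach to each pair $\{x,y\}\subset\T$ and to each site $x$ independent $m\times m$ matrices $J_{xy}$ and $J_x$ with i.i.d.\ standard Gaussian entries. Set $J_{yx}=J_{xy}^T$. For $\sigma\in G^\T$, let
\begin{equation}\label{e.H}
H(\sigma)=\frac{\beta}{\sqrt m}\sum_{\{x,y\}}\sqrt{v(x-y)}\,\Tr(\sigma_x^TJ_{xy}\sigma_y)+\frac h{\sqrt m}\sum_x\Tr(J_x^T\sigma_x).
\end{equation}
The quenched Gibbs measure $\av{\cdot}$ has density proportional to $e^{H}$ with respect to Haar measure. The average over the disorder is denoted by $\E$.
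\end{definition}

For $G=\{\pm1\}$ this is the long-range Edwards--Anderson model. For $G=SO(2)$, each pair term is a random amplitude times $\cos(\theta_x-\theta_y+\omega_{xy})$, where $\omega_{xy}$ is uniform. This is a gauge glass. When $h=0$, every realization of $H$ is invariant under the global symmetry $\sigma_x\mapsto\sigma_xk$, $k\in G$.

\subsubsection{Main result.} In the next two statements one may take $\gamma=1/2400$.

\begin{theorem}\label{th.order}
Let $d\ge1$, $d<a<2d$ and $v(y)=|y|^{-a}$. There are $\beta^*,C<\infty$, depending only on $d,a,m$, such that for all $\beta\ge\beta^*$, $h\ge0$, $L\ge1$ and $x,y\in\T$,
\[
\E\Big[\big|\av{\sigma_x\sigma_y^T}\big|^2\Big]\ \ge\ 1-\frac{C}{(\log\beta)^{\gamma}} .
\]
\end{theorem}

\begin{remark}
The exponent $2d$ cannot be increased in low dimensions. For the Ising chain this is the result of \cite{COE}. For $G=SO(2)$ and $d\le2$, Proposition \ref{p.MW} shows that there is no order as soon as $a\ge2d$.
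\end{remark}

For Ising spins, $\av{\sigma_0}$ vanishes at $h=0$. It does not become small if the field is removed after the volume has been sent to infinity. In other words, the Edwards--Anderson order parameter is positive.

\begin{corollary}\label{c.EA}
In the setting of Theorem \ref{th.order}, let $G=\{\pm1\}$. For all $\beta\ge\beta^*$ and all $h>0$,
\[
\liminf_{L\to\infty}\E\big[\av{\sigma_0}^2\big]\ge1-C(\log\beta)^{-\gamma}.
\]
\end{corollary}

\subsection{Replica symmetry breaking.}
Take $G=\{\pm1\}$ and, for $y\ne0$,
\begin{equation}\label{e.v}
v(y)=\mathcal N^{-1}(\rho+|y|)^{-a},\qquad \rho\ge0,
\end{equation}
where $\mathcal N$ is chosen so that $\sum_{y\in\Z^d}v(y)=1$. With this normalization the mean-field critical point is $\beta=1$. Let $R=|\T|^{-1}\sum_x\sigma^1_x\sigma^2_x$ be the overlap of two independent samples from the Gibbs measure.

\begin{theorem}\label{th.rsb}
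Let $d\ge1$ and $\beta>1$. There are $\kappa,h_0>0$, depending only on $\beta$, with the following property. Assume one of the following:
\begin{enumerate}
\item[(i)] $\rho=0$, and $a-d>0$ is small enough in terms of $d,\beta$;
\item[(ii)] $d<a<2d$, and $\rho$ is large enough in terms of $d,a,\beta$.
\end{enumerate}
Then for all $0\le h\le h_0$,
\begin{equation}\label{e.rsb}
\liminf_{L\to\infty}\Big(\E\av{R^2}-\big(\E\av{R}\big)^2\Big)\ge\kappa .
\end{equation}
If $0<h\le h_0$, the order parameter also fails to be self-averaging:
\begin{equation}\label{e.nsa}
\liminf_{L\to\infty}\Var\Big(\frac1{|\T|}\sum_{x\in\T}\av{\sigma_x}^2\Big)\ge\frac\kappa3 .
\end{equation}
\end{theorem}

\begin{remark}
The parameters $a$ and $\rho$ stay fixed as $L\to\infty$, and case (i) is the pure power law of \cite{KAS}. At $h=0$, \eqref{e.rsb} gives spin glass order at the chosen $\beta>1$. For $h>0$ the spin flip symmetry is absent, and \eqref{e.rsb} says that the overlap still does not concentrate. Thus the droplet scenario of \cite{FH} does not describe these models.
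\end{remark}

\section{The gauge transformation for unbiased disorder}\label{s.gauge}

We shall need to add multi-spin terms to \eqref{e.H}, so we work in a larger class of models. Let $V$ be a finite set and $\Gamma=G^V$. A \emph{field} is a Gaussian process on $\Gamma$ of the form
\[
X(\sigma)=(g,\pi(\sigma)w).
\]
Here $\pi$ is an orthogonal representation of $\Gamma$ on a finite-dimensional Euclidean space, $w$ is a unit vector and $g$ is a standard Gaussian vector. Its covariance is $\E X(\sigma)X(\sigma')=\xi(\sigma^{-1}\sigma')$, where $\xi(\tau)=(w,\pi(\tau)w)$ is called the \emph{kernel}. A product of kernels is a kernel, as one sees by taking tensor products.

A \emph{spin glass} is a finite sum
\[
H=\sum_k\sqrt{t_k}\,X_k
\]
of independent fields, and $t_k\ge 0$ is the \emph{variance} given to $X_k$. The model \eqref{e.H} is of this form. Its pair fields have kernels $\tau_x\cdot\tau_y$ and variances $\beta^2v(x-y)$.

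Replicas $\sigma^1,\sigma^2,\dots$ are independent samples from the Gibbs measure. We write $\Pp$ for the joint law of the disorder and the replicas, so that expectation under $\Pp$ is $\E\av{\cdot}$. We also set $\xi^{ij}=\xi((\sigma^i)^{-1}\sigma^j)$.

Let $F(t)=\E\log\int e^{H}d\sigma$ and $q_k=\E\av{\xi_k^{12}}=\E|\av{\pi_k(\sigma)w_k}|^2\in[0,1]$. Gaussian integration by parts gives
\begin{equation}\label{e.ibp}
\E\av{X_k(\sigma^1)}=\sqrt{t_k}\,(1-q_k),\qquad \partial_{t_k}F=\tfrac12(1-q_k).
\end{equation}
In particular $F$ is $C^1$ on the closed orthant. Consider a line $t+\lambda\dot t$, with $t_k>0$ whenever $\dot t_k\neq0$, and put $c_k=\dot t_k/(2\sqrt{t_k})$. Differentiating twice and using \eqref{e.ibp}, we obtain at $\lambda=0$
\begin{equation}\label{e.second}
\frac{d^2F}{d\lambda^2}=\E\Var_{\av\cdot}\Big(\sum_kc_kX_k\Big)-\sum_kc_k^2(1-q_k).
\end{equation}

The following lemma takes the place of the independence available on the Nishimori line. We use the Brascamp--Lieb inequality \cite{BL} in this form: if a probability density $e^{-W}$ on a Euclidean space satisfies $\operatorname{Hess}W\ge I$, then the linear form $(\,\cdot\,,c)$ has variance at most $|c|^2$.

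\begin{lemma}\label{l.gauge}
For every spin glass and all real numbers $c_k$,
\[
\Var_{\Pp}\Big(\sum_kc_kX_k(\sigma^1)\Big)\le\sum_kc_k^2 .
\]
\end{lemma}

\begin{proof}
Put $g=(g_k)_k$, $\pi=\bigoplus_k\pi_k$ and $w=(\sqrt{t_k}w_k)_k$. Let
\[
Z(g)=\int e^{(g,\pi(\sigma)w)}\,d\sigma .
\]
The pair $(g,\sigma^1)$ has density proportional to $e^{-|g|^2/2+(g,\pi(\sigma^1)w)}/Z(g)$. For fixed $\sigma^1$, make the orthogonal change of variables
\[
\tilde g=\pi(\sigma^1)^Tg .
\]
Invariance of Haar measure gives $Z(g)=Z(\tilde g)$. Therefore $\tilde g$ has density proportional to
\[
\exp\big(-\tfrac12|\tilde g|^2+(\tilde g,w)-\log Z(\tilde g)\big).
\]
The function $\log Z$ is convex, so Brascamp--Lieb applies. It remains to note that $\sum_kc_kX_k(\sigma^1)=(\tilde g,(c_kw_k)_k)$.
\end{proof}

\begin{remark}
Apply the lemma to the whole Hamiltonian \eqref{e.H} with $h=0$. It gives $0\le\partial_\beta^2F\le\frac12|\T|\sum_yv(y)$. So for any summable $v$, including the nearest-neighbour case, the specific heat is bounded at each temperature uniformly in the volume, and there is no latent heat.
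\end{remark}

We next obtain the identities of \cite{GG}, with no averaging over parameters and no dependence on $V$.

\begin{corollary}\label{c.GG}
Let $\xi$ be the kernel of a field which has variance $t>0$ in $H$. For $n\ge2$ and any function $f$ of $\sigma^1,\dots,\sigma^n$ with $|f|\le1$,
\[
\Big|\,n\,\E\av{f\xi^{1,n+1}}-\E\av f\,\E\av{\xi^{12}}-\sum_{j=2}^n\E\av{f\xi^{1j}}\Big|\le t^{-1/2}.
\]
\end{corollary}

\begin{proof}
Call the field $X$. Integration by parts gives
\[
\E\av{fX(\sigma^1)}=\sqrt t\;\E\Big\langle f\Big(1+\sum_{j=2}^n\xi^{1j}-n\xi^{1,n+1}\Big)\Big\rangle .
\]
By \eqref{e.ibp}, the left side of the claim equals $t^{-1/2}|\mathrm{Cov}_\Pp(f,X(\sigma^1))|$. This covariance is at most $1$ in absolute value by Lemma \ref{l.gauge}.
\end{proof}

\section{Symmetry breaking for group valued spins}\label{s.order}

For two replicas and $A\subset V$, define
\[
\tau_x=(\sigma^1_x)^T\sigma^2_x,\qquad R_A=\frac1{|A|}\sum_{x\in A}\tau_x,\qquad \|Y\|=\big(\E\av{|Y|^2}\big)^{1/2}.
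\]
The correlation in Theorem \ref{th.order} is
\begin{equation}\label{e.corr}
\E\big|\av{\sigma_x\sigma_y^T}\big|^2=\E\av{\tau_x\cdot\tau_y}=1-\tfrac12\|\tau_x-\tau_y\|^2 .
\end{equation}

Fix two sets $A,A'\subset V$ of the same size, which may intersect. We call a spin glass \emph{symmetric} if its law is invariant under an involution of $V$ which exchanges $A$ and $A'$.

Let $e_1,\dots,e_m$ be the standard basis of $\R^m$. Let $\mathcal E$ consist of the vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$. For $B\in\{A,A'\}$ and $e\in\mathcal E$, the function $e^TR_Be$ is the kernel of the field $|B|^{-1/2}\sum_{x\in B}(g_x,\sigma_xe)$. We call these $2|\mathcal E|$ functions the \emph{basic kernels}.

The \emph{perturbation of strength $u$} is defined as follows. For each monomial of degree at most $\log u$ in the basic kernels, including the constant one, add to $H$ an independent field with that kernel and with variance $u$. The total added variance is
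\begin{equation}\label{e.U}
U\le u\,(1+\log u)^{2|\mathcal E|}.
\end{equation}
A symmetric spin glass remains symmetric after this perturbation.

\begin{lemma}\label{l.sync}
There are $u_0,C$, depending only on $m$, such that the following holds. If the perturbation of strength $u\ge u_0$ is added to any symmetric spin glass, then
\[
\|R_A-R_{A'}\|^2\le C(\log u)^{-1/600}.
\]
\end{lemma}

We postpone the proof to Section \ref{s.sync} and first derive Theorem \ref{th.order}. The perturbation is only a tool, and it is removed in the first step.

\medskip
\noindent\textbf{Step 1. Two blocks.}

\begin{proposition}\label{p.two}
Consider a symmetric spin glass, with $|A|=|A'|=N$. Suppose that for all distinct $x,y\in A\cup A'$ it contains the pair field with kernel $\tau_x\cdot\tau_y$, with variance $t_{xy}\ge s/N^2$. If $s\ge s_0(m)$, then
\[
\|R_A-R_{A'}\|^2\le C(m)(\log s)^{-1/600}.
\]
\end{proposition}

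\begin{proof}
Let $\chi=(\one_A-\one_{A'})/N$. For $|\lambda|\le\frac12$, replace each $t_{xy}$ by $t_{xy}+\lambda s\chi_x\chi_y$. For $x,y\in A\cup A'$ these variances are at least $s/(2N^2)$. The model stays symmetric, because the involution changes $\chi$ into $-\chi$.

Let $\varphi(\lambda)$ be the free energy $F$ of this model, and let $D(\lambda)$ be its value of $\|R_A-R_{A'}\|^2$. Since $\sum_x\chi_x=0$ and $|\tau_x|=1$, \eqref{e.ibp} gives
\begin{equation}\label{e.der}
\varphi'(\lambda)=\frac s4\sum_{x,y}\chi_x\chi_y\big(1-\E\av{\tau_x\cdot\tau_y}\big)=-\frac s4D(\lambda).
\end{equation}
At most $2N^2$ pairs are modified. For each of them the coefficient in \eqref{e.second} satisfies $c_{xy}^2\le s/(2N^2)$. Hence $\varphi''\ge-s$, and for $0<\delta\le\frac12$,
\begin{equation}\label{e.semi}
\frac{s\delta}4D(0)\le\varphi(-\delta)-\varphi(0)+\frac{s\delta^2}2 .
\end{equation}

Now add the perturbation of strength $u=\sqrt s$, and denote the new quantities by $\tilde\varphi$ and $\tilde D$. By \eqref{e.ibp} and \eqref{e.U}, we have $0\le\tilde\varphi-\varphi\le U/2\le s^{2/3}$ for $s$ large. The identity \eqref{e.der} also holds for $\tilde\varphi$ and $\tilde D$. By Lemma \ref{l.sync}, $\tilde D(\lambda)\le C(\log s)^{-1/600}$ for every $|\lambda|\le\frac12$. Therefore
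\[
\varphi(-\delta)-\varphi(0)\le s^{2/3}+Cs\delta(\log s)^{-1/600}.
\]
Insert this in \eqref{e.semi} and take $\delta=s^{-1/6}$.
\end{proof}

\noindent\textbf{Step 2. Iteration over scales.}
We return to the torus. For $\ell\le L$, let $Q_\ell=\{0,\dots,\ell-1\}^d$ and let
\[
P_\ell f(x)=\ell^{-d}\sum_{z\in Q_\ell}f(x+z).
\]
Thus $P_\ell\tau(x)=R_{x+Q_\ell}$ and $P_L\tau(x)=R_\T$.

\begin{proposition}\label{p.scales}
Let $0<a<2d$. There are $s_1,C$, depending only on $d,a,m$, with the following property. Suppose that the model \eqref{e.H} satisfies
\begin{equation}\label{e.hyp}
\beta^2v(y)\ge s\,\ell^{-2d}\max(1,|y|/\ell)^{-a}\qquad\text{for all }y\ne0,
\end{equation}
for some integer $1\le\ell\le L$ and some $s\ge s_1$. Then, for every $h\ge0$ and $x\in\T$,
\[
\|P_\ell\tau(x)-R_\T\|\le C(\log s)^{-1/2400}.
\]
\end{proposition}

\begin{proof}
Choose $c>0$ such that $\theta:=2d-a(1+c)>0$. Put
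\[
n_j=\big\lceil\exp\big((1+c)^j-1\big)\big\rceil,\qquad \ell_j=\min(\ell n_j,L).
\]
Then $n_0=1$ and $n_{j+1}\le2e^cn_j^{1+c}$. Let $J$ be the first index with $\ell_J=L$.

Take $j<J$, $x\in\T$ and $z\in Q_{\ell_{j+1}}$. Consider the cubes $A=x+Q_{\ell_j}$ and $A'=A+z$. They are exchanged by a point reflection of $\T$, and such a reflection preserves the law of \eqref{e.H}. Any two points of $A\cup A'$ are at distance at most $2\ell n_{j+1}$. By \eqref{e.hyp}, Proposition \ref{p.two} applies with $N=(\ell n_j)^d$ and with $s$ replaced by
\[
s_j=s\,n_j^{2d}(2n_{j+1})^{-a}.
\]
For $s$ large,
\[
\log s_j\ge\tfrac12\log s+\theta(1+c)^j\ge c'(\log s)^{1/2}(1+c)^{j/2}.
\]
Averaging the conclusion of Proposition \ref{p.two} over $z$ gives
\begin{equation}\label{e.step}
\big\|P_{\ell_j}\tau(x)-P_{\ell_{j+1}}P_{\ell_j}\tau(x)\big\|\le C(\log s)^{-1/2400}(1+c)^{-j/2400}.
\end{equation}
Let $S_j=P_{\ell_j}\cdots P_{\ell_0}\tau$. The operators $P_{\ell_i}$ commute. So $S_j(x)-S_{j+1}(x)$ is an average of differences of the form appearing in \eqref{e.step}, and it obeys the same bound. Finally, $S_0=P_\ell\tau$ and $S_J=R_\T$. Summing over $j$ completes the proof.
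\end{proof}

\begin{proof}[Proof of Theorem \ref{th.order}]
The hypothesis \eqref{e.hyp} holds with $\ell=1$ and $s=\beta^2$. Hence $\|\tau_x-R_\T\|\le C(\log\beta)^{-1/2400}$ for every $x$. By \eqref{e.corr},
\begin{equation}\label{e.strong}
\E\big|\av{\sigma_x\sigma_y^T}\big|^2\ge1-C(\log\beta)^{-1/1200}. \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.EA}]
The random field term in \eqref{e.H} is a single field with kernel $R=R_\T$ and variance $h^2|\T|$. Let $q=\E\av R=\E\av{\sigma_0}^2$. Corollary \ref{c.GG}, with $n=2$ and $f=R^{12}$, gives as $L\to\infty$
\begin{equation}\label{e.GG2}
2\,\E\av{R^{12}R^{13}}=q^2+\E\av{R^2}+o(1).
\end{equation}
By Cauchy--Schwarz,
\[
\av{R^{12}R^{13}}=\Big\langle\Big(\frac1{|\T|}\sum_x\sigma_x\av{\sigma_x}\Big)^2\Big\rangle\le\frac1{|\T|}\sum_x\av{\sigma_x}^2=\av R .
\]
Thus $(1-q)^2\le1-\E\av{R^2}+o(1)$. We conclude by averaging \eqref{e.strong} over $x$ and $y$.
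\end{proof}

\section{Synchronization of overlaps}\label{s.sync}

This section proves Lemma \ref{l.sync}. Throughout, $H$ contains the perturbation of strength $u$, and $u$ is large in terms of $m$ only. We use the small parameters
\[
\eta=(\log u)^{-1/33},\qquad\delta=\eta^{1/3},\qquad\eps=\delta^{1/6}=(\log u)^{-1/594},
\]
and we set $k=\lceil1/\eta\rceil$.

The letter $K$ denotes a convex combination of basic kernels. We view it as a function of two configurations, and write $K^{ij}=K(\sigma^i,\sigma^j)$. It is a scalar product of unit vectors,
\[
K(\sigma,\sigma')=(\phi(\sigma),\phi(\sigma')),
\]
where $\phi(\sigma)$ lists suitable multiples of the vectors $\sigma_xe$.

For a polynomial $\psi$, let $\|\psi\|_1$ be the sum of the absolute values of its coefficients. Bernstein polynomials give the following fact, with an absolute constant $C$.

\begin{quote}
(B) Let $\Lambda\ge2$. A $\Lambda$-Lipschitz function on $[-1,1]$ or $[-1,1]^2$ which is bounded by $\Lambda$ lies within uniform distance $1/\Lambda$ of a polynomial $\psi$ with $\deg\psi\le C\Lambda^4$ and $\|\psi\|_1\le e^{C\Lambda^4}$.
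\end{quote}

\subsection{Tilting the Gibbs measure.}
The next lemma is a finite-volume, one-sided form of the invariance property of \cite{Pan13}. Here it comes directly from a Gaussian shift.

\begin{lemma}\label{l.tilt}
Let $\psi$ be a polynomial in one variable of degree at most $\log u$. Put $\zeta=\|\psi\|_1^2/u$ and $Z_\psi(\sigma)=\av{e^{\psi(K(\sigma,\cdot))}}$. For every event $E$ defined in terms of $\sigma^1,\dots,\sigma^n$,
\[
\E\Big\langle\one_E\,\frac{\exp\big(\sum_{j=2}^n\psi(K^{1j})\big)}{Z_\psi(\sigma^1)^n}\Big\rangle\ \ge\ e^{-\E\av{\psi(K^{12})}-1-\zeta/2}\,\big(\Pp(E)-\zeta\big).
\]
\end{lemma}

\begin{proof}
Expand $\psi(K)=\sum_\alpha\psi_\alpha\xi_\alpha$, where the $\xi_\alpha$ are kernels of the perturbation. Then $\sum_\alpha|\psi_\alpha|\le\|\psi\|_1$. For fixed $\sigma^1$, shift each Gaussian vector $g_\alpha$ by
\[
z_\alpha=u^{-1/2}\psi_\alpha\,\pi_\alpha(\sigma^1)w_\alpha .
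\]
This adds $\psi(K(\sigma^1,\sigma))$ to $H(\sigma)$. The number $|z|^2$ does not depend on $\sigma^1$ and is at most $\zeta$.

Use the formula $\E f(g+z)=\E[f(g)e^{(z,g)-|z|^2/2}]$, and then integrate over $\sigma^1$. We obtain
\[
\E\Big\langle\one_E\,\frac{\exp\big(\psi(1)+\sum_{j=2}^n\psi(K^{1j})\big)}{Z_\psi(\sigma^1)^n}\Big\rangle=e^{-|z|^2/2}\,\E\av{\one_Ee^{Y}},
\]
where $Y=u^{-1/2}\sum_\alpha\psi_\alpha X_\alpha(\sigma^1)$. By \eqref{e.ibp}, the mean of $Y$ under $\Pp$ is $\psi(1)-\E\av{\psi(K^{12})}$. By Lemma \ref{l.gauge}, its variance is at most $\zeta$. So $Y$ falls below its mean by more than $1$ with probability at most $\zeta$, and the claim follows.
\end{proof}

\subsection{Duplicating a replica.}
We now replace one replica by $k$ well separated copies. It matters for the final rate that all the copies are produced at once.

\begin{lemma}\label{l.dup}
Let $2\le n\le k+2$ and $\eta^{-3}\le b\le\eta^{-7}$. Let $c\in\R$ satisfy $\Pp(K^{12}\le c)\ge\eta^2$. Let $E$ be a set of $n$-tuples of configurations on which $K^{1j}\le c$ for all $2\le j\le n$, and suppose that $\Pp(E)\ge e^{-b\eta^2/2}$.

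Then, with probability at least $\frac12e^{-bk}$, the replicas $\sigma^{1,1},\dots,\sigma^{1,k},\sigma^2,\dots,\sigma^n$ satisfy
\[
(\sigma^{1,i},\sigma^2,\dots,\sigma^n)\in E\ \text{ for all }i,\qquad K(\sigma^{1,i},\sigma^{1,i'})\le c+\eta\ \text{ for all }i\ne i'.
\]
\end{lemma}

\begin{proof}
Let $\psi_0$ equal $0$ on $(-\infty,c]$ and $b$ on $[c+\eta,\infty)$, and be linear in between. Apply (B) with $\Lambda=\eta^{-8}$. We get a polynomial $\psi$ of degree at most $C\eta^{-32}\le\log u$, with $|\psi-\psi_0|\le1/n$ on $[-1,1]$. Moreover
\[
\zeta\le\exp\big(C\eta^{-32}-\eta^{-33}\big)\le\tfrac12\Pp(E).
\]

Let $W(\sigma)=\av{\one\{K(\sigma,\cdot)>c+\eta\}}$ be the Gibbs weight of the configurations close to $\sigma$. We have the three bounds
\[
\sum_{j=2}^n\psi(K^{1j})\le1\ \text{ on }E,\qquad \E\av{\psi(K^{12})}\le b(1-\eta^2)+1,
\]
\[
Z_\psi(\sigma)^{n}\ge e^{-1}\max\big(1,e^bW(\sigma)\big).
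\]
Lemma \ref{l.tilt} therefore gives
\begin{equation}\label{e.count}
\E\Big\langle\frac{\one_E}{\max(e^{-b},W(\sigma^1))}\Big\rangle\ge e^{-6}\,\Pp(E)\,e^{b\eta^2}\ge e^{-6}e^{b\eta^2/2}>1+4k^2b .
\end{equation}
The last inequality holds because $b\eta^2\ge1/\eta$, while $k^2b$ is at most a power of $1/\eta$.

On the other hand, the left side of \eqref{e.count} equals
\[
\int_{e^{-b}}^\infty\Pp\big(E,\ W(\sigma^1)\le r\big)\frac{dr}{r^2}\ \le\ 1+b\sup_{e^{-b}\le r\le1}\frac{\Pp(E,\ W(\sigma^1)\le r)}r .
\]
So there is a deterministic $r\in[e^{-b},1]$ with $\Pp(E,\ W(\sigma^1)\le r)\ge4k^2r$.

Given the disorder and $\sigma^2,\dots,\sigma^n$, consider the set
\[
S=\{\sigma:\ (\sigma,\sigma^2,\dots,\sigma^n)\in E,\ W(\sigma)\le r\},
\]
and let $M$ be its Gibbs weight. The mean of $M$ is at least $4k^2r$. Hence $M'=M\one\{M\ge2k^2r\}$ has mean at least $2k^2r\ge e^{-b}$.

Conditionally, $k$ new replicas all belong to $S$ with probability $M^k$. The probability that they all belong to $S$ and that some pair has $K>c+\eta$ is at most $\binom k2M^{k-1}r$. This is at most $M^k/4$ when $M\ge2k^2r$. By Jensen's inequality, the required event has probability at least $\frac34\E\av{(M')^k}\ge\frac12e^{-bk}$.
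\end{proof}

\begin{corollary}\label{c.bary}
Let $n\in\{2,3\}$. Let $E$ be a set of $n$-tuples with $\Pp(E)\ge\eta^2$, on which $c-\eta\le K^{12}\le c$ and, if $n=3$, also $K^{13},K^{23}\le c$.

Then there exist configurations $\sigma^{1,i},\sigma^{2,j}$ $(1\le i,j\le k)$, and $\sigma^3$ if $n=3$, such that all the tuples $(\sigma^{1,i},\sigma^{2,j})$, respectively $(\sigma^{1,i},\sigma^{2,j},\sigma^3)$, belong to $E$, and such that
\[
|\bar\phi_1-\bar\phi_2|^2\le8\eta,\qquad\text{where }\ \bar\phi_p=\frac1k\sum_{i=1}^k\phi(\sigma^{p,i}).
\]
\end{corollary}

\begin{proof}
Note that $\Pp(K^{12}\le c)\ge\Pp(E)\ge\eta^2$. Apply Lemma \ref{l.dup} with $b=\eta^{-3}$. This yields an event involving at most $k+2$ replicas, of probability at least $e^{-3\eta^{-4}}$. On it, $K(\sigma^2,\cdot)\le c$ for all the other replicas.

Apply Lemma \ref{l.dup} again to this event, with $b=\eta^{-7}$ and with $\sigma^2$ in the role of the first replica. This is allowed since $3\eta^{-4}\le\eta^{-5}/2$. The resulting event has positive probability, so it is not empty. On it,
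\[
|\bar\phi_p|^2\le c+\eta+2/k\le c+3\eta\quad(p=1,2),\qquad(\bar\phi_1,\bar\phi_2)\ge c-\eta . \qedhere
\]
\end{proof}

\subsection{Ultrametricity and symmetry of the overlap.}
Let $\operatorname{gap}(K)$ be the median of the three numbers $K^{12},K^{13},K^{23}$ minus their minimum. Ultrametricity is the statement that this gap vanishes.

\begin{lemma}\label{l.ultra}
For every $K$ as above, $\Pp(\operatorname{gap}(K)>\delta)\le\delta$. For $B\in\{A,A'\}$,
\[
\Pp\Big(\max_{p,p'}\big[(R_B)_{pp'}-(R_B)_{p'p}\big]>\delta\Big)\le\delta .
\]
\end{lemma}

\begin{proof}
Suppose that the first claim fails. Relabel the replicas, and cut $[-1,1]$ into intervals of length $\eta$. We find $c$ such that the event
\[
E=\{c-\eta\le K^{12}\le c,\quad K^{12}\ge K^{23}>K^{13}+\delta\}
\]
has probability at least $\delta\eta/18\ge\eta^2$. Take the configurations given by Corollary \ref{c.bary}, and average the inequality $K^{23}-K^{13}>\delta$ over $i$ and $j$. We get
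\[
\delta<(\phi(\sigma^3),\bar\phi_2-\bar\phi_1)\le\sqrt{8\eta}.
\]
This is impossible for small $\eta$, since $\delta=\eta^{1/3}$.

For the second claim, use $K=\frac1m\Tr R_B$, which is the average of the basic kernels $e_p^TR_Be_p$. If the claim fails, there are $p,p',c$ such that
\[
E=\{c-\eta\le K^{12}\le c,\quad(R_B)_{pp'}-(R_B)_{p'p}>\delta\}
\]
has probability at least $\delta\eta/(3m^2)\ge\eta^2$. Apply Corollary \ref{c.bary} with $n=2$. Define the matrices
\[
\bar\sigma^1_x=\frac1k\sum_i\sigma_x^{1,i},\qquad\bar\sigma^2_x=\frac1k\sum_j\sigma_x^{2,j},\qquad M=\frac1{|B|}\sum_{x\in B}(\bar\sigma^1_x)^T\bar\sigma^2_x .
\]
Averaging over $i,j$ gives $M_{pp'}-M_{p'p}>\delta$. However,
\[
\frac1{|B|}\sum_{x\in B}|\bar\sigma_x^1-\bar\sigma_x^2|^2=|\bar\phi_1-\bar\phi_2|^2\le8\eta .
\]
So each entry of $M$ is within $\sqrt{8m\eta}$ of the corresponding entry of the symmetric matrix $|B|^{-1}\sum_{x\in B}(\bar\sigma^1_x)^T\bar\sigma^1_x$. This is again a contradiction.
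\end{proof}

\begin{proof}[Proof of Lemma \ref{l.sync}]
Fix $e\in\mathcal E$, and let $Y=e^TR_Ae$ and $Y'=e^TR_{A'}e$. Since the model is symmetric, the pairs $(Y,Y')$ and $(Y',Y)$ have the same law. We claim that
\begin{equation}\label{e.claim}
\Pp(Y-Y'>\eps)\le\eps .
\end{equation}

Suppose not. Then for some $\alpha\in\frac\eps2\Z$, the event
\[
S=\{Y^{12}\ge\alpha+\tfrac\eps2,\ \ Y'^{12}\le\alpha\}
\]
has probability at least $\eps^2/6$. Choose a $C/\eps$-Lipschitz function $\psi_0(y,y')$ with values in $[0,1]$, which equals $1$ on $\{y'\ge\alpha+\frac\eps2,\ y\le\alpha\}$ and vanishes outside $\{y'\ge\alpha+\frac{3\eps}8,\ y\le\alpha+\frac\eps8\}$. By symmetry, $\E\av{\psi_0(Y,Y')}\ge\eps^2/6$.

Approximate $\psi_0$ by a polynomial using (B) with $\Lambda=\eps^{-6}$. Each of its monomials is a kernel of the perturbation. Apply Corollary \ref{c.GG} to each of them, with $n=2$ and $f=\one_S$. The total error is at most $C\eps^6+e^{C\eps^{-24}}u^{-1/2}\le C'\eps^6$. Dropping the nonnegative term $\E\av{\one_S\psi_0(Y^{12},Y'^{12})}$, we get
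\[
\E\av{\one_S\,\psi_0(Y^{13},Y'^{13})}\ge\tfrac12(\eps^2/6)^2-C'\eps^6\ge\eps^5 .
\]
So, with probability at least $\eps^5$,
\begin{equation}\label{e.cross}
Y^{12}\ge Y^{13}+\tfrac{3\eps}8\qquad\text{and}\qquad Y'^{13}\ge Y'^{12}+\tfrac{3\eps}8 .
\end{equation}

Let $K=(Y+Y')/2$. Since $3\delta=3\eps^6<\eps^5$, Lemma \ref{l.ultra} provides a triple of configurations for which \eqref{e.cross} holds and the gaps of $Y$, $Y'$ and $K$ are all at most $\delta$. The first two gaps force
\[
Y^{23}\le Y^{13}+\delta,\qquad Y'^{23}\le Y'^{12}+\delta .
\]
Put $\mu=(Y^{13}+Y'^{12})/2$. Then $K^{23}\le\mu+\delta$, whereas \eqref{e.cross} gives $K^{12},K^{13}\ge\mu+3\eps/16$. Thus $\operatorname{gap}(K)\ge3\eps/16-\delta>\delta$. This contradiction proves \eqref{e.claim}.

By symmetry, $\Pp(|Y-Y'|>\eps)\le2\eps$ for each $e\in\mathcal E$. The numbers $e^TMe$, $e\in\mathcal E$, determine the symmetric part of a matrix $M$. The antisymmetric parts of $R_A$ and $R_{A'}$ are controlled by Lemma \ref{l.ultra}. Hence $|R_A-R_{A'}|\le C(m)\eps$ outside an event of probability $C(m)\eps$. Since $|R_A-R_{A'}|\le2$, we conclude that $\|R_A-R_{A'}\|^2\le C(m)\eps$.
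\end{proof}

\section{Replica symmetry breaking for Ising spins}\label{s.rsb}

Let $G=\{\pm1\}$ and $\sigma_B=\prod_{x\in B}\sigma_x$. In this case the gauge transformation can be applied to two replicas, and it yields a general inequality. For the limiting free energy of mean-field models, concavity in $\beta^2$ is due to Auffinger and Chen \cite{AC16}.

\begin{proposition}\label{p.concave}
Let $H=\sum_k\sqrt{t_k}\,g_k\sigma_{B_k}$, where the $B_k$ are arbitrary subsets of a finite set and the $g_k$ are independent standard Gaussians. Then $F$ is a concave function of $t=(t_k)$.
\end{proposition}

\begin{proof}
By continuity we may assume that all $t_k>0$. We show that \eqref{e.second} is nonpositive. Let $\tilde g_k=g_k\sigma^1_{B_k}$ and $\tau=\sigma^1\sigma^2$. As in Lemma \ref{l.gauge}, the conditional density of $\tilde g$ given $\tau$ is proportional to
\[
\exp\Big(-\tfrac12|\tilde g|^2+\sum_k\sqrt{t_k}\,\tilde g_k(1+\tau_{B_k})-2\log Z(\tilde g)\Big).
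\]
Brascamp--Lieb applies to this density. It is also invariant under the map $\tilde g_k\mapsto\tilde g_k\tau_{B_k}$. Indeed, this map preserves $Z$, and it only changes coordinates for which $1+\tau_{B_k}=0$.

The variable $Y=\sum_{k:\,\tau_{B_k}=-1}c_k\tilde g_k$ is odd under this map, so its conditional mean is zero. Consequently
\[
\E\av{Y^2}\le\sum_kc_k^2\,\Pp(\tau_{B_k}=-1)=\tfrac12\sum_kc_k^2(1-q_k).
\]
The values of $\sum_kc_kg_k\sigma_{B_k}$ at $\sigma^1$ and at $\sigma^2$ differ by $2Y$. So the first term of \eqref{e.second} equals $2\,\E\av{Y^2}$, which proves the claim.
\end{proof}

We need one classical fact about the Sherrington--Kirkpatrick model. With $z$ a standard Gaussian, let
\begin{align*}
\mathcal P(\beta)&=\lim_{N\to\infty}\frac1N\,\E\log\Big(2^{-N}\sum_\sigma e^{\beta N^{-1/2}\sum_{x<y}J_{xy}\sigma_x\sigma_y}\Big),\\
\mathrm{RS}(q)&=\E\log\cosh(\beta\sqrt q\,z)+\tfrac{\beta^2}4(1-q)^2 .
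\end{align*}
Then
\begin{equation}\label{e.AT}
\Delta(\beta):=\min_{0\le q\le1}\mathrm{RS}(q)-\mathcal P(\beta)>0\qquad\text{for all }\beta>1 .
\end{equation}
See \cite{Ton}. One can also argue from the Parisi formula \cite{Tal}. The Parisi functional takes the value $\mathrm{RS}(q)$ at the Dirac mass at $q$. Its minimizer is unique and contains $0$ in its support \cite{AC15a,AC15b}. But $q=0$ does not minimize $\mathrm{RS}$ when $\beta>1$.

\begin{proof}[Proof of Theorem \ref{th.rsb}]
Let $p=F/|\T|$ be the free energy per site of \eqref{e.H}, and set
\[
q_1=\E\av{\tau_0}=\E\av R\in[0,1],\qquad q_2=\sum_{y\in\T}v(y)\,\E\av{\tau_0\tau_y}.
\]
Below, $o(1)$ refers to $L\to\infty$. Note that $\sum_{y\in\T}v(y)=1-o(1)$.

\medskip
\noindent\textbf{Step 1. Comparison with mean field.}
Permuting the sites does not change $F$. Averaging the pair variances over all permutations makes them all equal to $\beta^2(1+o(1))/|\T|$. By Proposition \ref{p.concave} this can only increase $F$. Removing the random field by means of \eqref{e.ibp}, we find
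\begin{equation}\label{e.up}
p\le\mathcal P(\beta)+\tfrac12h^2+o(1).
\end{equation}

Next, a concave function lies below its tangent plane. Take the tangent plane at our model, and evaluate it at the model with no pair interaction and with a random field of variance $\beta^2q_1$ at each site. By \eqref{e.ibp},
\[
\E\log\cosh(\beta\sqrt{q_1}\,z)\le p+\tfrac12(\beta^2q_1-h^2)(1-q_1)-\tfrac{\beta^2}4(1-q_2)+o(1).
\]
Dropping the nonpositive term in $h^2$ and rearranging,
\[
\mathrm{RS}(q_1)\le p+\tfrac{\beta^2}4(q_2-q_1^2)+o(1).
\]
Put $h_0=\sqrt{\Delta(\beta)}$ and $\kappa=\Delta(\beta)/\beta^2$. By \eqref{e.AT} and \eqref{e.up}, for all $h\le h_0$,
\begin{equation}\label{e.link}
q_2-q_1^2\ge2\kappa-o(1).
\end{equation}

\noindent\textbf{Step 2. From the local overlap to the global one.}
By translation invariance, $\E\av{R^2}=\E\av{\tau_0R}$. Insert the local average $P_\ell\tau$ between $\tau$ and $R$. This gives, for any fixed $\ell$,
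\begin{equation}\label{e.locglob}
\big|q_2-\E\av{R^2}\big|\le\max_{z\in Q_\ell}\sum_{y\in\T}|v(y+z)-v(y)|+\|P_\ell\tau(0)-R\|+o(1).
\end{equation}
If $\Lambda\ge2$, $|y|\ge\Lambda\ell$ and $z\in Q_\ell$, then $|v(y+z)/v(y)-1|\le C(d)/\Lambda$. So the first term on the right of \eqref{e.locglob} is at most
\begin{equation}\label{e.mass}
\frac{C(d)}\Lambda+2\sum_{|y|\le(\Lambda+1)\ell}v(y).
\end{equation}
For the second term we use Proposition \ref{p.scales}. Since $\rho+|y|\le(\rho+\ell)\max(1,|y|/\ell)$, its hypothesis \eqref{e.hyp} holds with
\[
s=\beta^2\mathcal N^{-1}\ell^{2d}(\rho+\ell)^{-a}.
\]

In case (i), $\mathcal N$ is of order $1/(a-d)$. Take $\ell=\lceil(a-d)^{-4}\rceil$. As $a\downarrow d$ we have $s\to\infty$, and the sum in \eqref{e.mass} is $O((a-d)\log(\Lambda\ell))\to0$. For $a\le d+\frac12$, \eqref{e.hyp} also holds with $a$ replaced by $d+\frac12$. So the constants in Proposition \ref{p.scales} can be taken independent of $a$.

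In case (ii), $\mathcal N$ is of order $\rho^{d-a}$. Take $\ell=\lceil\rho^{3/4}\rceil$. As $\rho\to\infty$, $s$ is of order $\rho^{d/2}$, and the sum in \eqref{e.mass} is $O((\Lambda\ell/\rho)^d)\to0$.

In both cases, fix $\Lambda$ large first, and then choose $a$ or $\rho$. The right side of \eqref{e.locglob} is then at most $\kappa+o(1)$, uniformly in $h$. Together with \eqref{e.link}, this proves \eqref{e.rsb}.

\medskip
\noindent\textbf{Step 3. Fluctuations from sample to sample.}
This step follows the mean-field computation of \cite{Gue}. Let $h>0$. Apply Corollary \ref{c.GG} to the kernel $R$, with $n=3$ and $f=R^{23}$, and then use \eqref{e.GG2}:
\[
3\,\E\big[\av R^2\big]=q_1^2+2\,\E\av{R^{12}R^{13}}+o(1)=2q_1^2+\E\av{R^2}+o(1).
\]
Hence $\Var(\av R)=\frac13(\E\av{R^2}-q_1^2)+o(1)$. Since $\av R=|\T|^{-1}\sum_x\av{\sigma_x}^2$, this proves \eqref{e.nsa}.
\end{proof}

\section{Concluding remarks}\label{s.final}

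We first check that Theorem \ref{th.order} is sharp for the gauge glass in dimensions one and two. The proof is the usual Mermin--Wagner argument; compare \cite{EF}.

\begin{proposition}\label{p.MW}
Let $G=SO(2)$, $h=0$, $d\le2$ and $v(y)=|y|^{-a}$ with $a\ge2d$. For every $\beta$,
\[
\lim_{|y|\to\infty}\limsup_{L\to\infty}\E\big|\av{\sigma_0\sigma_y^T}\big|^2=0 .
\]
\end{proposition}

\begin{proof}
The random walk on $\Z^d$ with step distribution proportional to $v$ is recurrent. So there is a finitely supported function $f$ with $f_0=\pi$ whose energy $\mathcal D=\sum_{\{x,x'\}}v(x-x')(f_x-f_{x'})^2$ is as small as we wish.

Take $L$ large. Let $\mu$ be the Gibbs measure, and let $\mu^\pm$ be its images under the rotation of each $\sigma_x$ by the angle $\pm f_x$. Write $H_{xx'}$ for the pair terms of $H$. The relative entropies satisfy
\[
\mathrm{KL}(\mu|\mu^+)+\mathrm{KL}(\mu|\mu^-)=2\sum_{\{x,x'\}}\big(1-\cos(f_x-f_{x'})\big)\av{H_{xx'}} .
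\]
By \eqref{e.ibp}, the mean of the right side is at most $\beta^2\mathcal D$. If $y$ lies outside the support of $f$, the rotation reverses the sign of $\sigma_0\sigma_y^T$. Pinsker's inequality then gives $\E|\av{\sigma_0\sigma_y^T}|^2\le\beta^2\mathcal D$.
\end{proof}

\begin{remark}
Our results do not cover nearest-neighbour interactions, because Proposition \ref{p.two} needs direct couplings between distant blocks. They also concern unbiased disorder only. With a bias, the gauge transformation leaves a second partition function in the numerator, and the proof of Lemma \ref{l.gauge} no longer applies.
\end{remark}

\begin{question}
Does Theorem \ref{th.order} hold for couplings $\pm|x-y|^{-a/2}$ with independent symmetric signs?
\end{question}

\begin{question}
Does \eqref{e.rsb} hold in a weak random field, at low temperature, for the pure power law with any $a\in(d,2d)$?
\end{question}

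\begin{question}
Can the error in Proposition \ref{p.two} be improved to a negative power of $s$?
\end{question}

\end{document}
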